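\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools,booktabs,enumitem}
\usepackage[authoryear]{natbib}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\Bh}{\mathfrak B}
\newcommand{\sH}{\mathsf H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\op}{\mathrm{op}}
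\newcommand{\Fr}{\mathrm F}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jo}{\langle\omega\rangle}

\begin{document}

\title[Covariance estimation for analytic Gaussian processes]{Sharp Asymptotic Theory of Covariance Estimation for Analytic Gaussian Processes: A Fixed Domain Acts as a Growing Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under fixed-domain asymptotics, a Gaussian process with a power-law spectrum reveals only a few high-frequency features of its kernel. For analytic kernels, including the sums and products used in machine learning, the whole spectral density is identifiable. However, sharp rates and limit laws have been available only for a single radial basis function (RBF) kernel. We give a general theory. Suppose the logarithm of the spectral density is asymptotic to $-\lambda|\omega|^\gamma$ with $\gamma\ge1$. Then $n$ noisy observations in a bounded subset of $\R^p$ determine the field on a ball of explicit radius $H_n$ and leave it unpredictable outside. They also carry Whittle's increasing-domain information for that ball. For lengthscale $l$, the radius is $l\sqrt{\log n/\log\log n}$ for the RBF kernel and $(l/\pi)\log\log n$ for the rational quadratic kernel. Consequently the covariance function can be estimated from one realization on a bounded domain without a parametric model. We find the minimax risk, including its constant, and show that it stays bounded away from zero when $\gamma<1$. We also prove that the joint maximum likelihood estimator for composite kernels is consistent, asymptotically normal and efficient. This covers sums of RBF kernels and the Mauna Loa kernel. The smoother components have the increasing-domain limit law, at rate $H_n^{-p/2}$.
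\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Gaussian processes (GPs) are standard models for unknown functions in spatial statistics, computer experiments and machine learning \citep{stein1999,rw2006}. Their kernels are usually assembled from a few basic pieces. Two common ones are the radial basis function (RBF) and rational quadratic (RQ) kernels,
\begin{equation}\label{eq:kernels}
 K^{\rm RBF}(x)=s\exp\Bigl(-\frac{|x|^2}{2l^2}\Bigr),\qquad
 K^{\rm RQ}(x)=s\Bigl(1+\frac{|x|^2}{l^2}\Bigr)^{-\nu}.
\end{equation}
Practitioners add and multiply such pieces and compute the maximum likelihood estimator (MLE). They then interpret the fitted components as a trend, a seasonal effect or short-range variation \citep{duvenaud2013,wilson2013}. The best-known example is the Mauna Loa kernel of \citet[Section~5.4.3]{rw2006}.

Two asymptotic frameworks are used to study such estimates. When the domain increases, the whole kernel can be learned, and the information is the volume of the domain times Whittle's integral \citep{whittle1954,guyon1982,mardia1984}. When the domain is fixed and the spectrum follows a power law, only finitely many high-frequency coefficients can be learned \citep{zhang2004,castruccio2026a}. Analytic kernels fit neither description. Their parameters are identifiable on a fixed domain \citep{qaqish2025}, but identifiability says nothing about precision. \citet{qbl2026} recently found the rates and the limit law of the MLE for one RBF kernel with a nugget. There, both kernel parameters are determined by the tail of the spectrum. Most parameters of a composite kernel are not, and neither is the value of an unrestricted covariance function at a given lag.

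This leaves the following question: \emph{how much does a bounded domain reveal about an analytic kernel, and does the MLE extract it?}

We answer it for spectral densities $f$ with $\log f(\omega)\sim-\lambda|\omega|^\gamma$, in every dimension and for irregular designs. For $\gamma\ge1$ there is an explicit radius $H_n\to\infty$, which we call the \emph{horizon}, with the following properties.
\begin{enumerate}[leftmargin=*]
\item Kriging recovers the field inside the ball of radius $H_n$ and nothing outside it. The Fisher information about the bulk of the spectrum is asymptotically the volume of this ball times Whittle's integral (Theorem~\ref{thm:horizon}).
\item For composite kernels, the global MLE of all parameters is consistent, asymptotically normal and efficient. Every component other than the roughest is estimated as if the ball had been observed (Theorem~\ref{thm:mle} and Corollary~\ref{cor:composite}).
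\item Without a parametric model, the minimax risk for the covariance at a given lag is asymptotically Bartlett's variance divided by the volume of the ball. For $\gamma<1$ the risk does not tend to zero (Theorem~\ref{thm:minimax}).
\end{enumerate}
For analytic kernels the two frameworks therefore have the same limit theory in the bulk of the spectrum, once the volume of the domain is replaced by the volume of the ball. To first order, the size and shape of the actual domain do not matter.

The main difficulty is to show that the data contain no more information than extrapolation to the horizon delivers. We prove that every linear statistic of bounded variance, viewed as a function of frequency, is locally band-limited with bandwidth $H_n$. One logarithmic potential gives both this bound and the extrapolation scheme, which is why the constants match.

Section~\ref{sec:back} describes the model and earlier work. Section~\ref{sec:theory} states the results, Section~\ref{sec:examples} works out examples, and Section~\ref{sec:disc} discusses limitations. The appendices contain all proofs.

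\section{Background and related work}\label{sec:back}

\subsection{Background}

Let $F$ be a centered stationary GP on $\R^p$ with an even spectral density $f$ and kernel $K(x)=\int e^{i\omega\cdot x}f(\omega)\,d\omega$. The data are
\begin{equation}\label{eq:model}
 Y_{n,i}=F(x_i)+\varepsilon_i,\qquad i=1,\dots,n.
\end{equation}
The locations $x_i=x_{n,i}$ are deterministic. The errors are independent $N(0,t)$ variables, independent of $F$, with nugget $t>0$. Thus $Y_n\sim N_n(0,C_n)$ with $C_n=[K(x_i-x_j)]+tI_n$.

We can write $F(x)=\int e^{i\omega\cdot x}\sqrt{f(\omega)}\,\mathcal W(d\omega)$ for a Hermitian white noise $\mathcal W$. For $\varphi\in L^2(\R^p)$ with $\varphi(-\omega)=\overline{\varphi(\omega)}$, put
\[
 F_\varphi(x)=\int e^{i\omega\cdot x}\varphi(\omega)\,\mathcal W(d\omega).
\]
When $f>0$, these fields are the linear filters of $F$. They include $F=F_{\sqrt f}$, its derivatives and its band-pass components.

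\subsection{Related work on fixed-domain kernel inference}

For power-law spectra the theory is now extensive. \citet{zhang2004} showed that the Mat\'ern variance and range cannot be separated when $p\le3$. \citet{chen2023} showed that the smoother components of a Mat\'ern mixture are in general not identifiable. \citet{castruccio2026a,castruccio2026b} characterized the estimable parameters for spectra with a power-law expansion and proved that the MLE is efficient for them; see also \citet{simas2026}. That theory explicitly excludes spectra that decay faster than every power. \citet{lahiri1996} showed that familiar variogram estimators are inconsistent on a fixed domain, and \citet{zz2005} compared the two frameworks as finite-sample approximations.

Less is known for analytic kernels. It is classical that a bounded interval determines a stationary process whose spectrum decays fast enough. The dividing line is governed by the integral $\int|\log f(\omega)|(1+\omega^2)^{-1}d\omega$ of Krein's prediction theory \citep{dym1976}. \citet{qaqish2025} proved identifiability for a broad class of holomorphic kernels, including sums and products. \citet{loh2000} proved consistency of a sieve MLE for the RBF kernel on a lattice.

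The closest work is \citet{qbl2026}. With $b_n=\log n/\log\log n$, they showed that the MLEs of the RBF variance and lengthscale are asymptotically normal at the minimax rates $b_n^{-p/2}$ and $b_n^{-(p+2)/2}$. We borrow three ideas from them: recovering Taylor coefficients by least squares, isolating the nugget by a low-rank approximation, and localizing the MLE through affinities in the manner of \citet{ih1981}. Their separation and derivative bounds use a triangular expansion special to the RBF kernel, which our proofs do not need.

Extrapolation of a deterministic analytic function from noisy data was studied by \citet{ibragimov2000}, \citet{demanet2019}, \citet{batenkov2019} and \citet{trefethen2020}. Extrapolation distances of the same order as $H_n$ occur in that literature. \citet{koehler2025} give related quantitative results on weighted polynomial approximation. Our potential is the equilibrium potential of \citet{mhaskar1984}, written as a mixture of Green functions as in \citet{buyarov1999}. To our knowledge, the information limit, the nonparametric minimax risk and the limit theory for composite kernels are new.

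\section{Theory}\label{sec:theory}

\subsection{Problem setup, assumptions, and notations}

\begin{assumption}[Design]\label{ass:design}
All locations satisfy $|x_i|\le L$ for a fixed $L$. For some fixed cube $Q$ centered at the origin, the fill distance $h_n(Q)=\sup_{x\in Q}\min_i|x-x_i|$ is at most $n^{-1/p+o(1)}$.
\end{assumption}

Centering $Q$ loses nothing, by stationarity. Grids and quasi-uniform designs satisfy the assumption. So does almost every i.i.d.\ sample from a density bounded below on $Q$. Clustered and repeated locations are allowed.

\begin{definition}[Tail and horizon]
Let $\gamma,\lambda>0$. We say that $f$ has \emph{tail $(\gamma,\lambda)$} if $\log f$ is bounded on bounded sets and $\log f(\omega)=-(\lambda+o(1))|\omega|^\gamma$ as $|\omega|\to\infty$. Put
\begin{equation}\label{eq:mu}
 b_n=\frac{\log n}{\log\log n},\qquad \frac1{\gamma'}=1-\frac1\gamma,\qquad
 \mu(\lambda)=\frac{\lambda}{2\int_0^{\pi/2}\sin^{\gamma-1}u\,du}.
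\end{equation}
The \emph{horizon} is
\begin{equation}\label{eq:H}
 H_n=H_n(\gamma,\lambda)=
 \begin{cases}
 1,&\gamma<1,\\
 (\lambda/\pi)\log\log n,&\gamma=1,\\
 \gamma'\mu(\lambda)^{1/\gamma}(\gamma'b_n/2)^{1/\gamma'},&\gamma>1,
 \end{cases}
\end{equation}
and $V_n$ is the volume of a ball of radius $H_n$ in $\R^p$.
\end{definition}

No smoothness of $f$ is required, and $f$ may be anisotropic apart from the leading term of its tail. The RBF kernel has tail $(2,l^2/2)$ and $H_n=l\sqrt{b_n}$. The RQ kernel with $\nu>p/2$ has tail $(1,l)$ and $H_n=(l/\pi)\log\log n$.

A \emph{bulk direction} is a real, even, measurable function $\varphi$ with $|\varphi(\omega)|\le Ce^{-c|\omega|^\gamma}$ for some $c,C>0$. Whittle's information per unit volume is
\[
 W(\varphi_1,\varphi_2)=\frac1{2(2\pi)^p}\int\varphi_1(\omega)\varphi_2(\omega)\,d\omega .
\]

The letters $c,C$ denote positive constants that do not depend on $n$. We write $\jo=(1+|\omega|^2)^{1/2}$. The operator, Frobenius (Hilbert--Schmidt) and nuclear norms are $\norm\cdot_\op$, $\norm\cdot_\Fr$ and $\norm\cdot_*$. Statements involving $n$ hold for all sufficiently large $n$.

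\subsection{The horizon}

\begin{theorem}[A fixed domain acts as a growing ball]\label{thm:horizon}
Let Assumption~\ref{ass:design} hold, and let $f$ have tail $(\gamma,\lambda)$ with $\gamma\ge1$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item \textbf{Sharp cutoff.} For every linear filter $F_\varphi$ and every $\epsilon\in(0,1)$,
\[
 \sup_{|x|\le(1-\epsilon)H_n}\Var\{F_\varphi(x)\mid Y_n\}\to0,\qquad
 \inf_{|x|\ge(1+\epsilon)H_n}\Var\{F_\varphi(x)\mid Y_n\}\to\Var F_\varphi(0).
\]
\item \textbf{Fisher information.} Let $\varphi_1,\dots,\varphi_k$ be bulk directions. The Fisher information $\cI_n$ of the family $f\cdot(1+\sum_j\delta_j\varphi_j)$ at $\delta=0$ satisfies
\[
 V_n^{-1}\cI_n\to[W(\varphi_i,\varphi_j)]_{i,j\le k}.
\]
\item \textbf{Local asymptotic normality.} For a bulk direction $\varphi$, the log likelihood ratio of $f\cdot(1+V_n^{-1/2}\varphi)$ against $f$ equals
\[
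 \Delta_n(\varphi)-\tfrac12W(\varphi,\varphi)+o_\PP(1)
\]
under $f$. Here $\Delta_n$ is linear in $\varphi$, and $\Delta_n(\varphi)\Rightarrow N(0,W(\varphi,\varphi))$.
\end{enumerate}
\end{theorem}

Part (iii) is the expansion of increasing-domain theory for a domain of volume $V_n$. In particular, the local experiments converge to the same Gaussian shift.

\subsection{MLE asymptotics}

We now take a parametric family with $\theta=(\alpha,\beta,t)$. The vector $\alpha=(\alpha_0,\alpha_1,\alpha_2)$ describes the tail of the spectrum. The vector $\beta$, of any finite dimension, describes the bulk.

\begin{assumption}[Parametric family]\label{ass:family}
The parameter space $\Theta$ is a compact subset of an open set $\mathcal U$ on which $\alpha_2>0$ and $t>0$. The true value $\theta^*$ is interior to $\Theta$. For a fixed $\gamma\ge1$ and all $\theta\in\mathcal U$,
\begin{equation}\label{eq:family}
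 \log f_\theta(\omega)=\alpha_0+\alpha_1\log\jo-\alpha_2|\omega|^\gamma+R_1(\alpha,\omega)+R_2(\alpha,\beta,\omega).
\end{equation}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The functions $R_1,R_2$ are $C^3$ in the parameters. On each compact subset of $\mathcal U$, their parameter derivatives of orders $0,\dots,3$ are bounded by $C\jo^{-c}$ and $Ce^{-c|\omega|^\gamma}$, respectively.
\item Distinct values of $(\alpha,\beta)$ give distinct kernels, and the functions $\partial_{\beta_j}\log f_{\theta^*}$ are linearly independent in $L^2$.
\end{enumerate}
The coordinate $\alpha_1$ may be held fixed, and $\beta$ may be absent.
\end{assumption}

Let $\widehat\theta_n$ maximize $\ell_n(\theta)=-\frac12\log\det C_n(\theta)-\frac12Y_n^\top C_n(\theta)^{-1}Y_n$ over $\Theta$. Let $\cI_n$ be the Fisher information at $\theta^*$, and let $H_n$ and $V_n$ correspond to the tail $(\gamma,\alpha_2^*)$. Put $m_n=b_n$ if $\gamma>1$ and $m_n=\log n$ if $\gamma=1$. With $\delta\theta=\theta-\theta^*$, define rescaled coordinates $h=(h_\alpha,h_\beta,h_t)=D_n\,\delta\theta$ by
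\begin{equation}\label{eq:h}
 h_\alpha=m_n^{p/2}\Bigl(\delta\alpha_0+\frac{\log m_n}{\gamma}\delta\alpha_1,\ \delta\alpha_1,\ m_n\delta\alpha_2\Bigr),\qquad
 h_\beta=V_n^{1/2}\delta\beta,\qquad h_t=n^{1/2}\delta t .
\end{equation}
Finally, let $J_n=D_n^{-\top}\cI_nD_n^{-1}$ and
\begin{equation}\label{eq:Wbeta}
 W_\beta=\frac1{2(2\pi)^p}\int\nabla_\beta\log f_{\theta^*}(\omega)\,\nabla_\beta\log f_{\theta^*}(\omega)^\top d\omega .
\end{equation}

\begin{theorem}[MLE asymptotics]\label{thm:mle}
Let Assumptions~\ref{ass:design} and~\ref{ass:family} hold.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item \textbf{Fisher information.} We have $J_n\succeq cI$. The blocks of $J_n$ linking two of $\alpha,\beta,t$ tend to zero. Moreover $J_{n,\beta\beta}\to W_\beta$ and $J_{n,tt}\to1/(2t^{*2})$.
\item \textbf{Consistency and rates.} $D_n(\widehat\theta_n-\theta^*)=O_\PP(1)$.
\item \textbf{Asymptotic normality.} If $M_n$ are square matrices with $M_n^\top M_n=\cI_n$, then $M_n(\widehat\theta_n-\theta^*)\Rightarrow N(0,I)$. Also
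\begin{equation}\label{eq:beta-limit}
 V_n^{1/2}(\widehat\beta_n-\beta^*)\Rightarrow N(0,W_\beta^{-1}),\qquad
 n^{1/2}(\widehat t_n-t^*)\Rightarrow N(0,2t^{*2}).
\end{equation}
\item \textbf{Efficiency.} For every fixed vector $u$,
\[
 \ell_n(\theta^*+M_n^{-1}u)-\ell_n(\theta^*)=u^\top M_n(\widehat\theta_n-\theta^*)-\tfrac12|u|^2+o_\PP(1).
\]
Thus the model is locally asymptotically normal, and the MLE attains the bound of H\'ajek's convolution theorem.
\end{enumerate}
\end{theorem}

\begin{remark}[Sparser designs]
\citet{qbl2026} assume only $h_n(Q)\le Cn^{-\kappa}$ for some $\kappa>0$. Coverage enters our proofs only through the number of points selected in Lemma~\ref{lem:recovery}, which is then at least $cn^{\kappa p}$. This multiplies the inner radius in Theorem~\ref{thm:horizon}(i) by $(\kappa p)^{1-1/\gamma}$. All rates, the limit law of $M_n(\widehat\theta_n-\theta^*)$ and efficiency are unaffected. For $\gamma=1$ the constants are unaffected too.
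\end{remark}

\subsection{Minimax optimality}

Next we drop the parametric model. Let $\cF(\gamma,\lambda,M)$ consist of all even measurable $f$ with
\[
 0\le f(\omega)\le Me^{-\lambda|\omega|^\gamma}.
\]
For a lag $x\in\R^p$ and a fixed nugget $t$, define the minimax risk
\[
 \mathcal R_n(x)=\inf_{\widehat K}\sup_{f\in\cF(\gamma,\lambda,M)}\E_f\{\widehat K-K(x)\}^2 ,
\]
where the infimum is over all measurable functions of $Y_n$.

\begin{theorem}[Exact nonparametric minimax risk]\label{thm:minimax}
Let Assumption~\ref{ass:design} hold and let $x\in\R^p$. If $\gamma\ge1$, then
\begin{equation}\label{eq:minimax}
 \lim_{n\to\infty}V_n\mathcal R_n(x)=2(2\pi)^pM^2\int e^{-2\lambda|\omega|^\gamma}\cos^2(\omega\cdot x)\,d\omega .
\end{equation}
If $0<\gamma<1$, then $\liminf_n\mathcal R_n(x)>0$.
\end{theorem}

The risk is therefore of order $b_n^{-p(1-1/\gamma)}$ for $\gamma>1$, of order $(\log\log n)^{-p}$ for $\gamma=1$, and of order one for $\gamma<1$. The last case agrees with classical results on equivalent Gaussian measures \citep{skorokhod1973}. The lag $x$ may exceed the diameter of the domain. The constant in \eqref{eq:minimax} is the variance of \citet{bartlett1946} at the envelope of the class. It is attained by extrapolating the field almost to the horizon and taking the sample covariance of the result.

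\subsection{Some useful corollaries}

\begin{corollary}[Composite kernels]\label{cor:composite}
Let Assumption~\ref{ass:design} hold and let $K_\theta=K^{(0)}+K^{(1)}_\beta$. Here $K^{(0)}$ is an RBF kernel with unknown $(s,l)$, or an RQ kernel with unknown $(s,l,\nu)$ and $\nu>p/2$. Let $(\gamma,\lambda)$ be its tail. Suppose that on an open neighborhood of a compact parameter space, with the truth in the interior of that space:
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $K^{(1)}_\beta$ is a kernel whose spectral density is $C^3$ in $\beta$, with derivatives of orders $0,\dots,3$ bounded by $Ce^{-(\lambda+c)|\omega|^\gamma}$, locally uniformly in the parameters;
\item $\beta\mapsto K^{(1)}_\beta$ is injective, and its partial derivatives at $\beta^*$ are linearly independent.
\end{enumerate}
Then Theorem~\ref{thm:mle} applies, after a smooth change of the parameters of $K^{(0)}$. In particular \eqref{eq:beta-limit} holds, and the MLE has the rates in Table~\ref{tab:rates}.
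\end{corollary}

\begin{table}[ht]
\centering
\caption{Rates of the MLE for composite kernels. The nugget has rate $n^{-1/2}$, and the RQ shape $\nu$ has rate $(\log n)^{-p/2}$. For a single RBF kernel, the rates for $l$ and $s$ are due to \citet{qbl2026}.}\label{tab:rates}
\begin{tabular}{lcccc}
\toprule
$K^{(0)}$&$H_n$&$l$&$s$&$\beta$\\
\midrule
RBF&$l\sqrt{b_n}$&$b_n^{-(p+2)/2}$&$b_n^{-p/2}$&$b_n^{-p/4}$\\[2pt]
RQ&$(l/\pi)\log\log n$&$(\log n)^{-(p+2)/2}$&$(\log n)^{-p/2}\log\log n$&$(\log\log n)^{-p/2}$\\
\bottomrule
\end{tabular}
\end{table}

Kernel structure is often selected by the Bayesian information criterion (BIC), as in \citet{duvenaud2013}. The BIC charges $\frac12\log n$ per parameter. This can exceed all the evidence that a smoother component provides.

\begin{corollary}[BIC discards true components]\label{cor:bic}
In the setting of Corollary~\ref{cor:composite}, consider the reduced model that omits $K^{(1)}_\beta$ and keeps the range of the other parameters. The maximized log likelihood of the true model exceeds that of the reduced model by at most $O_\PP(V_n)$. Hence, if $K^{(0)}$ is an RQ kernel, or an RBF kernel with $p\le2$, the BIC prefers the reduced model with probability tending to one.
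\end{corollary}

This happens even though the omitted component is consistently estimated by the MLE.

\subsection{Proof outline and key ideas}

\textbf{Statistics as functions of frequency.} The statistic $\sum_iv_iY_{n,i}$ corresponds to the exponential sum $g_v(\omega)=\sum_iv_ie^{i\omega\cdot x_i}$. Its variance is $\int|g_v|^2f+t|v|^2$. Derivatives of $F$ at the origin correspond to polynomials in $\omega$. The data can imitate all polynomials up to a degree $m\asymp m_n$.

\textbf{One potential, used twice.} Let $G_\sigma$ be the Green function of $\CC\setminus[-\sigma,\sigma]$ with pole at infinity. Choose $a$ with $\mu a^\gamma=m$, and put
\[
 U(z)=\int_0^aG_\sigma(z)\,d(\mu\sigma^\gamma).
\]
This function equals $\lambda|z|^\gamma/2$ on $[-a,a]$ and grows like $m\log|z|$ at infinity. Near the origin it grows like $H_n|\im z|$. A product of Chebyshev polynomials imitates $e^U$, and interpolation at its zeros approximates $e^{ix\omega}$ whenever $|x|<H_n$. This gives extrapolation. Conversely, Cauchy's formula shows that $|g_v|$ is essentially at most $e^U$ along every line. So $g_v$ contains no oscillation $e^{i\omega\cdot x}$ with $|x|>H_n$. A trace comparison in the style of \citet{landau1967} turns these two facts into Whittle's formula.

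\textbf{Separation and the MLE.} Three groups of statistics separate the three groups of parameters. Polynomials concentrated on a spherical shell of high frequencies detect $\alpha$. The extrapolated field on a lattice detects $\beta$. Contrasts that annihilate polynomials detect $t$. This localizes the global MLE, and a quadratic expansion completes the proof.

\section{Examples}\label{sec:examples}

\textbf{Sums of RBF kernels.} Let $K(x)=\sum_{j=1}^ks_je^{-|x|^2/(2l_j^2)}$ with $s_j>0$ and $l_1<\dots<l_k$. Take the first term as $K^{(0)}$. Condition (a) of Corollary~\ref{cor:composite} is immediate. Condition (b) holds because the functions $e^{-|x|^2/(2l^2)}$ and $|x|^2e^{-|x|^2/(2l^2)}$, for distinct $l$, are linearly independent. Every $(s_j,l_j)$ with $j\ge2$ is thus estimated at rate $b_n^{-p/4}$, with the covariance in \eqref{eq:beta-limit}. Adding a rougher component, however small its variance, changes the rate for a lengthscale from $b_n^{-(p+2)/2}$ to $b_n^{-p/4}$.

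\textbf{The Mauna Loa kernel.} Here $p=1$, the term $K^{(0)}$ is an RQ kernel with $\nu>1/2$, and
\[
 K^{(1)}_\beta(x)=s_1e^{-x^2/(2l_1^2)}+s_2e^{-x^2/(2l_2^2)}+s_3\exp\Bigl\{-\frac{x^2}{2l_3^2}-\frac{2\sin^2(\pi x)}{l_4^2}\Bigr\},\qquad l_1<l_2 .
\]
This function and its parameter derivatives are entire and have Gaussian decay in every horizontal strip. Shifting the contour in the Fourier integral gives (a). On the imaginary axis the last term dominates. Its growth there determines $l_4$, then $l_3$, then $s_3$. The same growth forces its three derivatives to have zero coefficients in any linear relation. So (b) reduces to the previous example. All eleven parameters, counting the nugget, are consistently and efficiently estimated. The seven parameters of $K^{(1)}_\beta$ converge at the rate $(\log\log n)^{-1/2}$, and by Theorem~\ref{thm:mle}(iv) no regular estimator does better.

\textbf{The variance without a model.} Suppose we know only that $f$ lies below the spectral density of an RBF kernel with parameters $(s,l)$. At $x=0$ the right side of \eqref{eq:minimax} is $2s^2(l\sqrt\pi)^p$, so
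\[
 \mathcal R_n(0)\sim2\,\Gamma(1+p/2)\,s^2\,b_n^{-p/2}.
\]
Within the RBF model the minimax risk is of order $b_n^{-p}$ \citep{qbl2026}. Giving up the model halves the exponent.

\section{Discussion and future work}\label{sec:disc}

For analytic kernels, denser sampling acts as a slow enlargement of the domain. This explains why features that cannot be learned for Mat\'ern fields can be learned here. It also shows how little their identifiability offers in practice. At $n=10^6$, formula \eqref{eq:H} gives about $2.3\,l$ for the RBF kernel and $0.84\,l$ for the RQ kernel.

These are first-order values. They ignore the diameter of the observed domain, which may well exceed them at realistic sample sizes. Standard errors should therefore use the exact information, as in the first statement of Theorem~\ref{thm:mle}(iii). A second-order expansion of the horizon would be useful.

Several cases remain open. The estimator in Theorem~\ref{thm:minimax} uses $(\gamma,\lambda)$, and we have not studied adaptation. Theorem~\ref{thm:mle} requires one isotropic component that is strictly rougher than the others. It gives only a lower bound for the information about that component. With crossing anisotropic tails we expect the ball to be replaced by a convex body. Spectral atoms, and hence exactly periodic components, are excluded.

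\appendix

\section*{Appendices: Overview}

Appendix~\ref{app:lemmas} collects standard facts and states the lemmas. Appendix~\ref{app:main} derives the results of Section~\ref{sec:theory} from them. Appendix~\ref{app:proofs} proves the lemmas.

\section{Lemmas}\label{app:lemmas}

\subsection{Notation and elementary facts}

Put $e_x(\omega)=e^{i\omega\cdot x}$, and $g_v=\sum_iv_ie_{x_i}$ for $v\in\CC^n$. Then $v^*C_nv=\int|g_v|^2f+t|v|^2$. Define $S_n:L^2(\R^p)\to\CC^n$ by $S_n^*v=\sqrt f\,g_{C_n^{-1/2}v}$, and let $\cA_n=S_n^*S_n$. Then $0\preceq\cA_n\preceq I$, and
\begin{equation}\label{eq:variational}
 |S_n\varphi|=\sup_{v^*C_nv\le1}|\langle\varphi,\sqrt fg_v\rangle|,\qquad
 \norm{(I-\cA_n)^{1/2}\varphi}^2=\min_v\bigl\{\norm{\varphi-\sqrt fg_v}^2+t|v|^2\bigr\}.
\end{equation}
In particular,
\begin{equation}\label{eq:postvar}
 \Var\{F_\varphi(x)\mid Y_n\}=\norm{(I-\cA_n)^{1/2}(\varphi e_x)}^2=\norm\varphi^2-|S_n(\varphi e_x)|^2 .
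\end{equation}
Functions also act as multiplication operators. The whitened covariance matrix of a perturbation $f\varphi$ is $B_n[\varphi]=S_n\varphi S_n^*$. Put
\[
 \rho_n(\omega)=f(\omega)\sup_{v^*C_nv\le1}|g_v(\omega)|^2\le nf(\omega)/t .
\]
The matrix $B_n[\varphi]$ is the integral of $\varphi(\omega)$ against positive rank-one matrices of trace $\rho_n(\omega)$. Hence
\begin{equation}\label{eq:B}
 \tr B_n[\varphi]=\int\varphi\rho_n,\qquad \norm{B_n[\varphi]}_*\le\int|\varphi|\rho_n,\qquad\norm{B_n[\varphi]}_\op\le\sup|\varphi| .
\end{equation}

We use five standard facts.

\textbf{(F1) Quadratic forms.} Let $X\sim N_n(0,I)$ and let $B$ be symmetric. Then $\norm{X^\top BX-\tr B}_{L^r}\le C_r\norm B_\Fr$ for $1\le r<\infty$. If $\frac12\tr B^2\to\sigma^2$ and $\norm B_\op\to0$, then $\frac12(X^\top BX-\tr B)\Rightarrow N(0,\sigma^2)$, by Lyapunov's theorem.

\textbf{(F2) Bhattacharyya distance.} The quantity $\Bh(P,P')=-\log\int\sqrt{dP\,dP'}$ is symmetric. It does not increase when a statistic, possibly randomized, is applied to both laws. For centered Gaussian laws with covariances $\Sigma,\Sigma'$ it equals $\frac12\sum_i\log\cosh(\frac12\log\kappa_i)$, where $\kappa_i$ are the eigenvalues of $\Sigma^{-1}\Sigma'$. Suppose that $v^\top\Sigma'v\ge e^{\delta-\eta}v^\top\Sigma v$ on a subspace of dimension $d$, with $\delta,\eta\ge0$. Then the min--max principle gives
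\begin{equation}\label{eq:subspace}
 \Bh\ge cd\min(\delta^2,\delta)-d\eta .
\end{equation}

\textbf{(F3) Polynomials.} Let $D\subset\R^p$ be a ball or cube with center $z_0$ and radius $r$. Let $q$ have degree at most $k$, where $k\ge1$. The coefficients of $q(z_0+r\,\cdot)$ are at most $C^k(\avg_D|q|^2)^{1/2}$, with $C$ depending only on $p$. Hence
\[
 |q(z)|\le C^k(1+|z-z_0|/r)^k(\avg_D|q|^2)^{1/2}.
\]
This follows by expanding $q$ in Legendre polynomials on an inscribed cube.

\textbf{(F4) Green functions.} Write $z=\sigma\cosh\zeta$ with $\operatorname{Re}\zeta\ge0$. Then
\[
 G_\sigma(z)=\operatorname{Re}\zeta=\log\bigl|(z/\sigma)(1+\sqrt{1-\sigma^2/z^2})\bigr|=|\im\arcsin(z/\sigma)| .
\]
This function vanishes on $[-\sigma,\sigma]$. For real $z$ it is nonincreasing in $\sigma$. It satisfies
\[
 \max\Bigl\{\operatorname{arcsinh}\frac{|\im z|}\sigma,\ \log\frac{|z|}\sigma\Bigr\}\le G_\sigma(z)\le\log\Bigl(1+\frac{2|z|}\sigma\Bigr),
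\]
and $G_\sigma(z)\le|\im z|/\sqrt{\sigma^2-|z|^2}$ for $|z|<\sigma$. The Chebyshev polynomials obey $\sinh(kG_\sigma(z))\le|T_k(z/\sigma)|\le e^{kG_\sigma(z)}$. With $\mu=\mu(\lambda)$ from \eqref{eq:mu}, integration by parts gives, for real $\xi$,
\begin{equation}\label{eq:abel}
 \int_0^\infty G_\sigma(\xi)\,d(\mu\sigma^\gamma)=\mu|\xi|^\gamma\int_0^1\frac{u^{\gamma-1}du}{\sqrt{1-u^2}}=\frac\lambda2|\xi|^\gamma .
\end{equation}
We also put
\begin{equation}\label{eq:sH}
 \sH(a)=\int_1^a\frac{d(\mu\sigma^\gamma)}\sigma=
 \begin{cases}O(1),&\gamma<1,\\ \mu\log a,&\gamma=1,\\ \gamma'\mu(a^{\gamma-1}-1),&\gamma>1.\end{cases}
\end{equation}
Thus $\sH(a)\sim H_n$ if $\gamma>1$ and $\mu a^\gamma\sim\gamma'b_n/2$, or if $\gamma=1$ and $a\asymp\log n$.

\textbf{(F5) Morrey's inequality.} Let $D\subset\R^k$ be a ball or cube of radius $T$, let $r=k+1$, and let $\zeta$ be $C^1$. The oscillation of $\zeta$ on $D$ is at most $CT(\avg_D|\nabla\zeta|^r)^{1/r}$. On a unit cube, $\sup|\zeta|^r\le C\int(|\zeta|^r+|\nabla\zeta|^r)$.

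\subsection{Auxiliary lemmas}

Assumption~\ref{ass:design} is in force throughout. The first three lemmas show what the data contain.

\begin{lemma}[Recovery of derivatives]\label{lem:recovery}
Fix $\gamma\ge1$ and $\lambda,M,t_+,A>0$. If $\gamma>1$, let $m=\lfloor c_0b_n\rfloor$ with any $c_0\in(0,\gamma'/2)$. If $\gamma=1$, let $m=\lfloor c_0\log n\rfloor$ with $c_0>0$ sufficiently small. There is a linear map $P\mapsto v(P)\in\CC^n$ on the polynomials of degree at most $m$ such that
\[
 \Bigl(\int|g_{v(P)}-P|^2f+t|v(P)|^2\Bigr)^{1/2}\le e^{-Am}\sup_{|\omega|\le m^{1/\gamma}}|P(\omega)|
\]
for all $f\in\cF(\gamma,\lambda,M)$ and $t\le t_+$. If $P(\omega)=q(i\omega)$ with $q$ real, then $v(P)$ is real.
\end{lemma}

\begin{lemma}[Weighted approximation]\label{lem:approx}
Fix $\gamma\ge1$, $\lambda>0$ and $\epsilon\in(0,1)$, and let $a$ be large. For $0\le x\le(1-\epsilon)\sH(a)$ there are polynomials $P_x$ of degree at most $\mu a^\gamma+1$, continuous in $x$ and with $P_0=1$, such that
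\[
 |e^{ix\xi}-P_x(\xi)|\le e^{-\sH(a)}(1+\xi^2)e^{\lambda|\xi|^\gamma/2},\qquad\xi\in\R .
\]
\end{lemma}

\begin{lemma}[Extrapolation]\label{lem:extrap}
Fix $\gamma\ge1$, $\lambda,M,t_+>0$ and $\epsilon\in(0,1)$. There are real linear statistics $\widehat F(x)$, continuous in $x$ and not depending on $f$ or $t$, such that
\[
 \E\{\widehat F(x)-F(x)\}^2\le Ce^{-H_n}
\]
for all $|x|\le(1-\epsilon)H_n$, all $f\in\cF(\gamma,\lambda,M)$ and all $t\le t_+$.
\end{lemma}

The next two lemmas show that the data contain nothing more. They use only the bound $|x_i|\le L$.

\begin{lemma}[Local band limitation]\label{lem:band}
Fix $\gamma,\lambda,\epsilon>0$ and $\psi\in C_c^\infty(\R^p)$. Let $H^+=(1+\epsilon)H_n$ if $\gamma\ge1$, and let $H^+$ be a large constant if $\gamma<1$. Suppose that $\int|g_v|^2e^{-\lambda|\omega|^\gamma}d\omega+|v|^2\le1$. Then
\begin{equation}\label{eq:band}
 \Bigl|\int\psi(\omega)g_v(\omega)e^{-i\omega\cdot x}d\omega\Bigr|\le C(|x|-H^+)^{-p-1},\qquad|x|\ge H^++1,
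\end{equation}
and $|g_v(0)|^2\le CH_n^p$. The constants do not depend on $v$.
\end{lemma}

\begin{lemma}[Bound on $\rho_n$]\label{lem:rho}
Let $f$ have tail $(\gamma,\lambda)$ with $\gamma>0$. For every $\eta>0$ and all $\omega$, we have $\rho_n(\omega)\le C_\eta H_n^pe^{\eta|\omega|^\gamma}$. Under Assumption~\ref{ass:family}, this bound is uniform on compact subsets of $\mathcal U$.
\end{lemma}

For the last two lemmas, let Assumption~\ref{ass:family} hold and fix a compact neighborhood $\Theta'\subset\mathcal U$ of $\Theta$. Put $\Lambda_n=\log\log n$ and $\epsilon_n=V_n^{-1/2}$. For a list $\mathsf I$ of coordinates of $h$, let $B_{\mathsf I}=C_n^{-1/2}(\partial_{\mathsf I}C_n)C_n^{-1/2}$.

\begin{lemma}[Covariance derivatives]\label{lem:deriv}
The following hold uniformly over $\Theta'$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item There is a subspace of $\R^n$ of codimension $O((\log n)^p)$, not depending on $\theta$, on which $\int|g_v|^2f_\theta\le n^{-2}|v|^2$.
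\item Let $B$ be a product of matrices $B_{\mathsf I}$ with $j\le3$ derivatives in total. Then $\norm B_\op\le C\epsilon_n^j$. Moreover
\[
 \norm B_\Fr^2\le C\Lambda_n^{p+2}\ \ (j=1),\qquad\norm B_\Fr\le C\epsilon_n\ \ (j=2),\qquad\norm B_*\le C\epsilon_n\ \ (j=3).
\]
\item If the coordinates $i,i'$ lie in different groups among $\alpha,\beta,t$, then $\tr(B_iB_{i'})\to0$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Separation]\label{lem:sep}
Let $P_{\theta,n}$ be the law of $Y_n$. Uniformly over $\theta\in\Theta'$, with $h=D_n(\theta-\theta^*)$,
\[
 \Bh(P_{\theta,n},P_{\theta^*,n})\ge c\min(|h|^2,|h|)-o(1).
\]
\end{lemma}

\section{Proofs of the main results}\label{app:main}

\subsection{Proof of Theorem~\ref{thm:horizon}}

\begin{proof}
\textbf{Part (i).} We prove, for every $\varphi\in L^2$, that
\begin{equation}\label{eq:inout}
 \sup_{|x|\le(1-\epsilon)H_n}\norm{(I-\cA_n)^{1/2}(\varphi e_x)}\to0,\qquad
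 \sup_{|x|\ge(1+\epsilon)H_n}|S_n(\varphi e_x)|\to0 .
\end{equation}
By \eqref{eq:postvar} this gives (i). Both suprema are seminorms in $\varphi$ bounded by $\norm\varphi$. So it suffices to treat a set of $\varphi$ with dense span.

For the first limit take $\varphi=\sqrt fe_y$ with $y\in\R^p$. These functions have dense span because $f>0$. The squared seminorm at $x$ is $\Var\{F(x+y)\mid Y_n\}$. For every $\lambda'<\lambda$, the density $f$ lies in some $\cF(\gamma,\lambda',M)$. Lemma~\ref{lem:extrap}, with $\epsilon/2$ and with $\lambda'$ close to $\lambda$, gives the limit.

For the second limit take $\varphi=\psi/\sqrt f$ with $\psi\in C_c^\infty$. These functions are dense because $\log f$ is locally bounded. For every $\lambda'>\lambda$ we have $f\ge ce^{-\lambda'|\omega|^\gamma}$. Hence \eqref{eq:variational} and Lemma~\ref{lem:band} give
\begin{equation}\label{eq:outer}
 |S_n(\varphi e_x)|\le C\{|x|-(1+\epsilon/2)H_n\}^{-p-1},\qquad|x|\ge(1+\epsilon)H_n .
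\end{equation}

\textbf{Part (ii).} The entries of $\cI_n$ are $\frac12\tr(B_n[\varphi_i]B_n[\varphi_j])$. By polarization it suffices to prove
\begin{equation}\label{eq:trace}
 V_n^{-1}\tr B_n[\varphi]^2\to(2\pi)^{-p}\norm\varphi^2 .
\end{equation}
Since $\cA_n\preceq I$, we have $\tr B_n[\varphi]^2\le\norm{S_n\varphi}_\Fr^2=\int\varphi^2\rho_n$. By Lemma~\ref{lem:rho}, the part of $\varphi$ outside a large ball contributes an arbitrarily small multiple of $V_n^{1/2}$ to $\norm{B_n[\varphi]}_\Fr$. We may thus assume that $\varphi$ is bounded with compact support.

Let $\Pi$ be the orthogonal projection onto the functions $\int_{|x|\le H_n}u(x)e_x\,dx$ with $u\in L^2$. For a bounded operator $T$ and $\chi\in L^2\cap L^\infty$, Plancherel's theorem gives
\[
 \norm{T\chi\Pi}_\Fr^2=(2\pi)^{-p}\int_{|x|\le H_n}\norm{T(\chi e_x)}^2dx .
\]
The same identity holds with $I-\Pi$ and $|x|>H_n$. The shell $\bigl||x|-H_n\bigr|\le\epsilon H_n$ has volume $O(\epsilon V_n)$. So \eqref{eq:inout} and \eqref{eq:outer} yield
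\begin{align}
 \norm{(I-\cA_n)^{1/2}\chi\Pi}_\Fr^2&=o(V_n),&&\chi\in L^2\cap L^\infty,\label{eq:HSin}\\
 \norm{S_n\chi(I-\Pi)}_\Fr^2&=o(V_n),&&\chi=\psi/\sqrt f,\ \psi\in C_c^\infty\text{ real}.\label{eq:HSout}
\end{align}
Now write
\begin{equation}\label{eq:split}
 \tr B_n[\varphi]^2=\int\varphi^2\rho_n-\norm{(I-\cA_n)^{1/2}\varphi S_n^*}_\Fr^2 .
\end{equation}
For $\chi$ as in \eqref{eq:HSout}, the two estimates give
\[
 \int\chi^2\rho_n=\norm{S_n\chi\Pi}_\Fr^2+o(V_n)=\norm{\chi\Pi}_\Fr^2+o(V_n)=(2\pi)^{-p}V_n\norm\chi^2+o(V_n).
\]
Such $\chi$, supported in a fixed ball, approximate $\varphi$ in $L^2$. On that ball $\rho_n\le CV_n$. Hence the first term of \eqref{eq:split} is $(2\pi)^{-p}V_n\norm\varphi^2+o(V_n)$.

For the second term choose $\psi=1$ on the support of $\varphi$. Then $\varphi=\chi_1\chi$ with $\chi_1=\varphi\sqrt f$ and $\chi=\psi/\sqrt f$. Inserting $\Pi+(I-\Pi)$ between the two factors gives
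\[
 \norm{(I-\cA_n)^{1/2}\varphi S_n^*}_\Fr\le\norm{(I-\cA_n)^{1/2}\chi_1\Pi}_\Fr\sup|\chi|+\sup|\chi_1|\,\norm{(I-\Pi)\chi S_n^*}_\Fr=o(V_n^{1/2}).
\]
This proves \eqref{eq:trace}.

\textbf{Part (iii).} Let $X=C_n^{-1/2}Y_n$ and $B=V_n^{-1/2}B_n[\varphi]$. Then $\norm B_\op\to0$ and $\frac12\tr B^2\to W(\varphi,\varphi)$. The log likelihood ratio is
\[
 -\tfrac12\log\det(I+B)+\tfrac12X^\top\{I-(I+B)^{-1}\}X=\tfrac12(X^\top BX-\tr B)-\tfrac14\tr B^2+o_\PP(1).
\]
The claim follows from (F1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mle}}

\begin{proof}
Let $k$ be the dimension of $\theta$ and put $r=k+1$. Write
\[
 \mathcal L(h)=\ell_n(\theta^*+D_n^{-1}h)-\ell_n(\theta^*),\qquad Z=e^{\mathcal L},\qquad\Delta_n=\nabla\mathcal L(0),\qquad\widehat h=D_n(\widehat\theta_n-\theta^*).
\]
Let $T_n=(\log\Lambda_n)^2$. Since $H_n\ge c\Lambda_n$, we have $T_n^3\epsilon_n\to0$. Also $T_n\norm{D_n^{-1}}_\op\to0$.

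\textbf{Localization.} Cover $\{h\in D_n(\Theta-\theta^*):|h|\ge T_n\}$ by the cubes $z+[0,1]^k$, $z\in\mathbb Z^k$, that meet it. These cubes lie in $D_n(\Theta'-\theta^*)$. On the cube with corner $z$, Lemma~\ref{lem:sep} gives $\E Z(h)^{1/2}\le Ce^{-c|z|}$.

Let $\theta$ correspond to $h$. Under $\theta$ we have $\partial_i\mathcal L(h)=\frac12(X^\top B_iX-\tr B_i)$ with $X$ standard normal. Two uses of the Cauchy--Schwarz inequality, followed by (F1) and Lemma~\ref{lem:deriv}(ii), give
\[
 \E\{Z^{1/2}|\nabla\mathcal L|^r\}\le(\E Z^{1/2})^{1/2}(\E_\theta|\nabla\mathcal L|^{4r})^{1/4}\le C\Lambda_n^Ce^{-c|z|}.
\]
Apply (F5) to $\zeta=Z^{1/(2r)}$. It follows that the supremum of $Z^{1/2}$ over the cube has mean at most $C\Lambda_n^Ce^{-c|z|}$. Since $Z(\widehat h)\ge1$, summing over the cubes gives
\begin{equation}\label{eq:local}
 \PP(|\widehat h|\ge T_n)\le C\Lambda_n^Ce^{-cT_n}\to0 .
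\end{equation}

\textbf{The Hessian.} With $X=C_n(\theta^*)^{-1/2}Y_n$, differentiation gives
\[
 [\nabla^2\mathcal L(0)+J_n]_{ii'}=\tfrac12(X^\top BX-\tr B),\qquad B=B_{ii'}-B_iB_{i'}-B_{i'}B_i .
\]
This is $O_\PP(\epsilon_n)$ by Lemma~\ref{lem:deriv}(ii). For $|h|\le T_n$, integrating the bound $\norm{B_i}_\op\le C\epsilon_n$ along a segment gives $C_n(\theta^*)\preceq2C_n(\theta)$. So $X_\theta=C_n(\theta)^{-1/2}Y_n$ has covariance at most $2I$.

Each third derivative of $\mathcal L$ is a finite combination of terms $\tr B$ and $X_\theta^\top BX_\theta$, where $B$ is a product with three derivatives in total. By the singular value decomposition, each term has $L^r$ norm at most $C\norm B_*\le C\epsilon_n$. Applying (F5) to the entries of $\nabla^2\mathcal L$, we obtain
\begin{equation}\label{eq:hessian}
 \sup_{|h|\le T_n}\norm{\nabla^2\mathcal L(h)+J_n}_\op=O_\PP(T_n\epsilon_n).
\end{equation}
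Therefore, uniformly over $|h|\le T_n$,
\begin{equation}\label{eq:quad}
 \nabla\mathcal L(h)=\Delta_n-J_nh+o_\PP(1),\qquad\mathcal L(h)=h^\top\Delta_n-\tfrac12h^\top J_nh+o_\PP(1).
\end{equation}

\textbf{Part (i).} Suppose $h_n^\top J_nh_n\to0$ along a subsequence, for some unit vectors $h_n$. The score $\Delta_n$ is centered with covariance $J_n$, so \eqref{eq:quad} gives $Z(h_n)\to1$ in probability. By Fatou's lemma $\liminf\E Z(h_n)^{1/2}\ge1$, which contradicts Lemma~\ref{lem:sep}. Hence $J_n\succeq cI$.

The off-diagonal blocks vanish by Lemma~\ref{lem:deriv}(iii). The functions $\partial_{\beta_j}\log f_{\theta^*}$ are bulk directions, so Theorem~\ref{thm:horizon}(ii) gives $J_{n,\beta\beta}\to W_\beta$. By Lemma~\ref{lem:deriv}(i), all but $O((\log n)^p)$ eigenvalues of $C_n(\theta^*)$ lie in $[t^*,t^*+n^{-2}]$. Hence $J_{n,tt}=\tr C_n^{-2}/(2n)\to1/(2t^{*2})$.

\textbf{Parts (ii)--(iv).} By \eqref{eq:local}, the MLE is interior with probability tending to one. Then $\nabla\mathcal L(\widehat h)=0$, and \eqref{eq:quad} gives
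\[
 J_n^{1/2}\widehat h=J_n^{-1/2}\Delta_n+o_\PP(1).
\]
For a unit vector $u$, the variable $u^\top J_n^{-1/2}\Delta_n$ is a centered quadratic form of variance one. Its matrix has operator norm $O(\epsilon_n)$. By (F1), $J_n^{-1/2}\Delta_n\Rightarrow N(0,I)$. This proves (ii).

We can write $M_n=O_nJ_n^{1/2}D_n$ with $O_n$ orthogonal, which gives the first limit in (iii). By (i), the $(\beta,t)$ block of $J_n^{-1}$ converges to $\operatorname{diag}(W_\beta^{-1},2t^{*2})$. This gives \eqref{eq:beta-limit}. Finally, (iv) is \eqref{eq:quad} at the bounded sequence $h=J_n^{-1/2}O_n^\top u$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:minimax}}

\begin{proof}
Let $\bar f=Me^{-\lambda|\omega|^\gamma}$, with kernel $\bar K$. Let $\varphi(\omega)=e^{-\lambda|\omega|^\gamma}\cos(\omega\cdot x)$. The right side of \eqref{eq:minimax} is $\Gamma_x=2(2\pi)^pM^2\norm\varphi^2$.

\textbf{Lower bound.} Fix $\eta\in(0,1)$. For $|\delta|\le\eta$, the density $f_\delta=(1-\eta)\bar f(1+\delta\varphi)$ lies in the class. Its kernel satisfies
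\[
 K_\delta(x)=K_0(x)+\delta(1-\eta)M\norm\varphi^2 .
\]
The covariance matrix at $\delta$ is at least $1-\eta$ times that at $0$. So the Fisher information at every $\delta$ is at most $I_n=\frac12(1-\eta)^{-2}\tr B_n[\varphi]^2$, where $B_n$ is formed from $f_0$.

The van Trees inequality \citep{gill1995}, with a cosine-squared prior on $[-\eta,\eta]$, says that every estimator of $\delta$ has maximal mean squared error at least $1/(I_n+\pi^2/\eta^2)$. Hence
\[
 \mathcal R_n(x)\ge\frac{(1-\eta)^2M^2\norm\varphi^4}{I_n+\pi^2/\eta^2}.
\]
If $\gamma\ge1$, then \eqref{eq:trace} gives $\liminf V_n\mathcal R_n(x)\ge(1-\eta)^4\Gamma_x$, and we let $\eta\to0$. If $\gamma<1$, then $I_n\le C\int\varphi^2\rho_n=O(1)$ by Lemma~\ref{lem:rho}. So the risk is bounded away from zero.

\textbf{Upper bound.} Let $D$ be the ball of radius $(1-2\epsilon)H_n$ centered at the origin. With $\widehat F$ from Lemma~\ref{lem:extrap}, put
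\[
 \widehat K=\avg_{y\in D}\widehat F(y)\widehat F(y+x),\qquad \mathcal Q(F)=\avg_{y\in D}F(y)F(y+x).
\]
By H\"older's inequality and Gaussian moment bounds, $\E\{\widehat K-\mathcal Q(F)\}^2\le Ce^{-H_n}=o(V_n^{-1})$ uniformly over the class. Also $\E\mathcal Q(F)=K(x)$.

Let $F'$ be an independent GP with spectral density $\bar f-f$. Then $\E\{\mathcal Q(F+F')\mid F\}$ equals $\mathcal Q(F)$ plus a constant. Therefore
\[
 \Var\mathcal Q(F)\le\Var\mathcal Q(F+F')=\frac1{|D|}\int\frac{|D\cap(D+z)|}{|D|}\bigl\{\bar K(z)^2+\bar K(z+x)\bar K(z-x)\bigr\}dz .
\]
By dominated convergence and Plancherel's theorem, the last integral tends to $(2\pi)^p\int\bar f^2\{1+\cos(2\omega\cdot x)\}=\Gamma_x$. Thus $\limsup V_n\mathcal R_n(x)\le(1-2\epsilon)^{-p}\Gamma_x$, and we let $\epsilon\to0$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:composite}]
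Write $f_\theta=f^{(0)}+f^{(1)}$. For the RBF kernel, $\log f^{(0)}=\alpha_0-\alpha_2|\omega|^2$ with $\alpha_2=l^2/2$ and $e^{\alpha_0}=s(l^2/2\pi)^{p/2}$.

For the RQ kernel, $f^{(0)}$ is $s$ times a smooth positive function of $(l,\nu)$ times $z^{\nu-p/2}\mathcal K_{\nu-p/2}(z)$. Here $z=l|\omega|$ and $\mathcal K$ is the modified Bessel function. We use the formula
\[
 z^{\kappa}\mathcal K_\kappa(z)=\frac{\sqrt\pi\,2^{-\kappa}e^{-z}}{\Gamma(\kappa+\frac12)}\int_0^\infty e^{-u}\{u(u+2z)\}^{\kappa-1/2}du .
\]
It shows that $\log f^{(0)}=\alpha_0+\alpha_1\log\jo-\alpha_2|\omega|+R_1$, with $\alpha_1=\nu-(p+1)/2>-\frac12$, $\alpha_2=l$, and
\[
 e^{R_1}=\frac1{\Gamma(\alpha_1+1)}\int_0^\infty e^{-u}u^{\alpha_1}\Bigl(\frac{u+2l|\omega|}{2l\jo}\Bigr)^{\alpha_1}du .
\]
For $|\omega|\le1$ this integral is bounded below. It is also bounded above, together with its parameter derivatives, because $2\alpha_1>-1$. For $|\omega|\ge1$ the fraction is at least $2^{-1/2}$ and equals $1+O((1+u)/|\omega|)$. So $R_1$ and its parameter derivatives are $O(\jo^{-1})$.

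In both cases the map from the parameters of $K^{(0)}$ to $\alpha$ is a diffeomorphism. Put $R_2=\log(1+f^{(1)}/f^{(0)})$. Parameter derivatives of $\log f^{(0)}$ grow at most polynomially in $\omega$, so (a) gives the required bounds on $R_2$. The tail of $f_\theta$ determines $\alpha$, so (b) gives Assumption~\ref{ass:family}(b). The rates follow from \eqref{eq:h}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bic}]
By \eqref{eq:local} and \eqref{eq:quad}, $\ell_n(\widehat\theta_n)-\ell_n(\theta^*)\le\frac12|J_n^{-1/2}\Delta_n|^2+o_\PP(1)=O_\PP(1)$. Let $C^*$ be the true covariance matrix, and let $C^-\preceq C^*$ be the same matrix without $K^{(1)}_{\beta^*}$. The log likelihood ratio of $C^*$ against $C^-$ is at most $\frac12Y_n^\top\{(C^-)^{-1}-(C^*)^{-1}\}Y_n$. This variable is nonnegative. Its mean is $\frac12\int(f^{(1)}/f^{(0)})\rho_n$, with $\rho_n$ formed from $f^{(0)}$. By Lemma~\ref{lem:rho} the mean is $O(V_n)$. In the stated cases $V_n=o(\log n)$.
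\end{proof}

\section{Proofs of the lemmas in Appendix~\ref{app:lemmas}}\label{app:proofs}

\subsection{Proof of Lemma~\ref{lem:recovery}}

\begin{proof}
Fix $\delta\le1$ with $Q_\delta=[-\delta,\delta]^p\subset Q$. The constants $C$ in this proof do not depend on $\delta$. Divide $Q_\delta$ into $N\ge n^{1-o(1)}$ congruent cubes of side at least $3h_n(Q)$. Select one design point in the interior of each.

Let $q$ be a real polynomial of degree at most $2m$. By Markov's inequality, $|q|\ge\frac12\sup_{Q_\delta}|q|$ on a subcube of side $\delta/(8pm^2)$. This subcube contains at least $cNm^{-2p}$ selected points. By (F3), the coefficient $q_{\mathbf k}$ of $x^{\mathbf k}$ therefore satisfies
\[
 |q_{\mathbf k}|\le C^m\delta^{-|\mathbf k|}\Bigl(N^{-1}\sum_{\rm selected}q(x_i)^2\Bigr)^{1/2}.
\]
By the Riesz representation there is $v^{\mathbf k}\in\R^n$, supported on the selected points, such that $\sum_iv_i^{\mathbf k}q(x_i)=q_{\mathbf k}$ for all such $q$, and
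\[
 \sum_i|v_i^{\mathbf k}|\le N^{1/2}|v^{\mathbf k}|\le C^m\delta^{-|\mathbf k|}.
\]
Apply this to the Taylor polynomial of $x\mapsto e^{i\omega\cdot x}$. For $|\mathbf k|\le m$ we get
\[
 \Bigl|g_{v^{\mathbf k}}(\omega)-\frac{(i\omega)^{\mathbf k}}{\mathbf k!}\Bigr|\le C^m\delta^{-m}\frac{(\sqrt p\,\delta|\omega|)^{2m+1}}{(2m+1)!}.
\]
The $L^2(f)$ norm of $|\omega|^{2m+1}$ is at most $C^mm^{2m/\gamma}$. So the right side has $L^2(f)$ norm at most $C^m\delta^mm^{-2m/\gamma'}$, where $1/\gamma'=0$ if $\gamma=1$.

For $P=\sum P_{\mathbf k}\omega^{\mathbf k}$ define $v(P)=\sum P_{\mathbf k}\,\mathbf k!\,i^{-|\mathbf k|}v^{\mathbf k}$. This is real when $P(\omega)=q(i\omega)$ with $q$ real. Suppose $|P|\le1$ on the ball of radius $m^{1/\gamma}$. Then (F3) gives $|P_{\mathbf k}|\le C^mm^{-|\mathbf k|/\gamma}$, and so $\sum|P_{\mathbf k}|\mathbf k!\le C^mm^{m/\gamma'}$. The quantity to be bounded is thus at most
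\[
 (C\delta)^mm^{-m/\gamma'}+(C/\delta)^mm^{m/\gamma'}N^{-1/2}.
\]
If $\gamma>1$, these terms are $n^{-c_0/\gamma'+o(1)}$ and at most $n^{c_0/\gamma'-1/2+o(1)}$, while $e^{-Am}=n^{-o(1)}$. If $\gamma=1$, first choose $\delta$ with $C\delta\le e^{-A-1}$. Then choose $c_0$ with $c_0\{A+\log(C/\delta)\}<\frac12$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:approx}}

\begin{proof}
Put $\eta=\epsilon/4$ and $\sH=\sH(a)$. Let $y\ge2$ be a large constant, to be chosen, and let $\sigma_*=\max\{y/\eta,2/(\mu\eta)\}$. Put $\sigma_j=a(1-\eta)^j$. Let $J$ be the first index with $\sigma_J<\sigma_*$. Define
\[
 k_j=\lfloor\mu(\sigma_j^\gamma-\sigma_{j+1}^\gamma)\rfloor,\qquad\Omega(z)=(1+z^2)\prod_{j<J}T_{k_j}(z/\sigma_j).
\]
The degree of $\Omega$ is at most $\mu a^\gamma+2$. Let $P_x$ interpolate $e^{ixz}$ at the zeros of $\Omega$, counted with multiplicity. It has the required degree, it is continuous in $x$, and $P_0=1$.

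\textbf{The real line.} For real $\xi$ and $\sigma\le\sigma_j$ we have $G_{\sigma_j}(\xi)\le G_\sigma(\xi)$. So (F4) and \eqref{eq:abel} give
\[
 |\Omega(\xi)|\le(1+\xi^2)e^{\lambda|\xi|^\gamma/2}.
\]

\textbf{The lines $\im z=\pm y$.} For $j<J$ we have $y/\sigma_j\le\eta$, so $G_{\sigma_j}(z)\ge(1-\eta)y/\sigma_j$ by (F4). Also $k_j\ge\mu\eta\sigma_j-1\ge\mu\eta\sigma_j/2$. For large $y$ it follows that $k_jG_{\sigma_j}(z)\ge1$, and hence
\[
 |T_{k_j}(z/\sigma_j)|\ge\tfrac13\exp\{(1-\eta)yk_j/\sigma_j\}.
\]
Comparison with the integral \eqref{eq:sH} gives $\sum_{j<J}k_j/\sigma_j\ge(1-\eta)\sH-C_y$. Moreover $J\log3\le C_1\sH$ with $C_1$ independent of $y$, because $J\le1+\eta^{-1}\log a$ and $\gamma\ge1$. Since $(1-\eta)^2\ge1-\epsilon/2$, we obtain
\[
 |\Omega(z)|\ge c_y|1+z^2|\exp\{(1-\epsilon/2)y\sH-C_1\sH\}.
\]

\textbf{The error.} All zeros of $\Omega$ lie in the strip $|\im z|<y$. Hermite's formula, over the boundary of this strip, reads
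\[
 e^{ix\xi}-P_x(\xi)=\frac{\Omega(\xi)}{2\pi i}\oint\frac{e^{ixz}\,dz}{\Omega(z)(z-\xi)} .
\]
On the boundary, $|e^{ixz}|\le e^{(1-\epsilon)y\sH}$ and $|z-\xi|\ge y$. The integral is therefore at most $C_y\exp\{-(\epsilon y/2-C_1)\sH\}$. Choose $y$ with $\epsilon y/2\ge C_1+2$, and then take $a$ large.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:extrap}}

\begin{proof}
Take $m$ from Lemma~\ref{lem:recovery} with $A=\lambda+1$. For $\lambda'<\lambda$ define $a$ by $\mu(\lambda')a^\gamma+1=m$, and form $\sH(a)$ from $\mu(\lambda')$. Choose $\lambda'$ close to $\lambda$ and, if $\gamma>1$, choose $c_0$ close to $\gamma'/2$. Then $\sH(a)\ge(1-\epsilon/2)H_n$ by \eqref{eq:sH}.

Write $x=|x|u$ with $|u|=1$. Apply Lemma~\ref{lem:approx} with $\lambda'$ and $\epsilon/2$, and put $P(\omega)=P_{|x|}(u\cdot\omega)$. Since $\lambda'<\lambda$, we have $\int|e_x-P|^2f\le Ce^{-2\sH(a)}$. Also $|P|\le e^{\lambda m}$ on the ball of radius $m^{1/\gamma}$. Hence $\widehat F(x)=\operatorname{Re}\sum_iv(P)_iY_{n,i}$ has mean squared error at most $C(e^{-2\sH(a)}+e^{-2m})\le Ce^{-H_n}$.
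\end{proof}

\subsection{Proof of Lemma~\ref{lem:band}}

\begin{proof}
\textbf{Reduction to lines.} Let $\psi$ be supported in $|\omega|\le w$, and write $x=|x|u$ with $|u|=1$. Fix $\lambda'>\lambda$ and $\eta>0$, and put $\mu=\mu(\lambda')$. For $\omega'\perp u$ with $|\omega'|\le w$, define
\[
 g(z)=g_v(\omega'+zu),\qquad\mathcal N(\omega')^2=\int_\R|g(\xi)|^2e^{-\lambda'|\xi|^\gamma}d\xi .
\]
We have $\lambda|\omega'+\xi u|^\gamma\le\lambda'|\xi|^\gamma+C$, so $\int_{|\omega'|\le w}\mathcal N^2\,d\omega'\le C$. When $p=1$ there is no $\omega'$, and $\mathcal N\le C$. The function $g$ is entire, and $|g(z)|\le\sqrt n\,e^{L|z|}$ because $|v|\le1$.

\textbf{The potential.} Choose an integer $m$ and numbers $a<\varrho$ as follows:
\[
\begin{array}{llll}
 \gamma>1:&m=\lceil(1+\eta)\gamma'b_n/2\rceil,&a=(m/\mu)^{1/\gamma},&\varrho=m;\\[2pt]
 \gamma\le1:&a=\log n,&m=\lceil(1+3L+\mu)a\rceil,&\varrho=3a.
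\end{array}
\]
In both cases
\begin{equation}\label{eq:budget}
 m\log(\varrho/a)\ge\tfrac12\log n+L\varrho .
\end{equation}
Let $\mathfrak m$ be the measure $d(\mu\sigma^\gamma)$ on $(0,a]$ plus an atom of mass $m-\mu a^\gamma\ge0$ at $a$. Its total mass is $m$. Put $U(z)=\int G_\sigma(z)\,d\mathfrak m(\sigma)$.

By (F4), $U$ is continuous, and $U(\xi)=\lambda'|\xi|^\gamma/2$ on $[-a,a]$. On the circle $|z|=\varrho$ we have $U\ge m\log(\varrho/a)$. So $|g|e^{-U}\le1$ there, by \eqref{eq:budget}.

Since $m$ is an integer, the function
\[
 \Phi(z)=z^{-m}\exp\Bigl\{-\int\log\frac{1+\sqrt{1-\sigma^2/z^2}}\sigma\,d\mathfrak m(\sigma)\Bigr\},
\]
with principal branches, is holomorphic on $\CC\setminus[-a,a]$. It satisfies $|\Phi|=e^{-U}$.

\textbf{Growth off the real line.} Let $z=\xi+iy$ with $|\xi|\le w$ and $0<|y|\le1$. Apply Cauchy's formula to $g\Phi$ on the region between the circle $|z|=\varrho$ and a contour that shrinks to $[-a,a]$. With the Cauchy--Schwarz inequality this gives
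\[
 |g(z)|e^{-U(z)}\le2+\frac1\pi\int_{-a}^a\frac{|g(\xi')|e^{-U(\xi')}}{|\xi'-z|}\,d\xi'\le2+\frac{\mathcal N(\omega')}{\sqrt{\pi|y|}} .
\]
By (F4) there is a constant $\sigma_0\ge1$ such that $G_\sigma(z)\le(1+\eta)|y|/\sigma$ for $\sigma\ge\sigma_0$. The values $\sigma<\sigma_0$ contribute $O(1)$ to $U(z)$. Hence
\[
 U(z)\le C+(1+\eta)|y|\{\sH(a)+(m-\mu a^\gamma)/a\}.
\]
The term $(m-\mu a^\gamma)/a$ is bounded. By \eqref{eq:sH}, the right side is at most $C+H^+|y|$ once $\eta$ and $\lambda'-\lambda$ are small. We conclude that
\begin{equation}\label{eq:growth}
 |g(\xi+iy)|\le C\{1+\mathcal N(\omega')\}|y|^{-1/2}e^{H^+|y|}.
\end{equation}

\textbf{The Fourier integral.} Write $\psi_0(\xi)=\psi(\omega'+\xi u)$. Take $\chi\in C_c^\infty(-1,1)$ equal to one near zero, and form the usual almost analytic extension
\[
 \widetilde\psi(\xi+iy)=\chi(y)\sum_{j=0}^{p+1}\frac{(iy)^j}{j!}\psi_0^{(j)}(\xi).
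\]
It satisfies $|\bar\partial\widetilde\psi|\le C|y|^{p+1}$, uniformly in $u$ and $\omega'$. Green's formula in the lower half-plane and \eqref{eq:growth} give
\begin{align*}
 \Bigl|\int\psi_0(\xi)g(\xi)e^{-i\xi|x|}d\xi\Bigr|
 &\le2\iint_{y<0}|\bar\partial\widetilde\psi|\,|g|\,e^{-|y||x|}\,d\xi\,dy\\
 &\le C\{1+\mathcal N(\omega')\}\int_0^1y^{p+1/2}e^{-(|x|-H^+)y}dy .
\end{align*}
Integrating over $\omega'$ proves \eqref{eq:band}.

Finally take $\psi(0)=1$, and let $I(x)$ be the integral in \eqref{eq:band}. Then $g_v(0)=(2\pi)^{-p}\int I(x)\,dx$, and $\norm I_{L^2}\le C$ by Plancherel's theorem. The region $|x|\le2H^++1$ contributes at most $CH_n^{p/2}$, by the Cauchy--Schwarz inequality. The rest contributes $O(1)$, by \eqref{eq:band}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rho}}

\begin{proof}
The tail condition gives $f(\omega)\le Ce^{-(\lambda-\eta/2)|\omega|^\gamma}$. It also gives, for a sufficiently large $\lambda''$ and all $\omega,\zeta\in\R^p$,
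\[
 f(\omega+\zeta)\ge ce^{-(\lambda+\eta/2)|\omega|^\gamma}e^{-\lambda''|\zeta|^\gamma}.
\]
Let $v^*C_nv\le1$. We have $g_v(\omega+\zeta)=g_{v'}(\zeta)$ with $v_i'=v_ie^{i\omega\cdot x_i}$, and
\[
 \int|g_{v'}(\zeta)|^2e^{-\lambda''|\zeta|^\gamma}d\zeta+|v'|^2\le Ce^{(\lambda+\eta/2)|\omega|^\gamma}.
\]
Since $H_n(\gamma,\lambda'')\asymp H_n$, the last assertion of Lemma~\ref{lem:band} gives $|g_v(\omega)|^2\le CH_n^pe^{(\lambda+\eta/2)|\omega|^\gamma}$. Multiply by $f(\omega)$. Under \eqref{eq:family}, all constants can be chosen uniformly on compact sets.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:deriv}}

\begin{proof}
\textbf{Part (i).} Let $d=\lceil A'\log n\rceil$. Consider the vectors $v$ with $\sum_iv_iq(x_i)=0$ for all polynomials $q$ of degree less than $d$. They form a subspace of codimension $O((\log n)^p)$. For a unit vector in it, Taylor's formula gives
\[
 |g_v(\omega)|\le\sqrt n\min\{1,(L|\omega|)^d/d!\}.
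\]
Choose $A$ so that $\int_{|\omega|>A\log n}f_\theta\le n^{-4}$, which is possible since $\gamma\ge1$. Then choose $A'$ so that $|g_v|\le n^{-2}$ on $|\omega|\le A\log n$. This proves (i). It also shows that
\[
 \int\rho_n=\tr(I-tC_n^{-1})\le C(\log n)^p .
\]

\textbf{Parts (ii) and (iii).} Attach a size and a dimension to each group of coordinates:
\[
 (\tau_\beta,N_\beta)=(\epsilon_n,V_n),\qquad(\tau_\alpha,N_\alpha)=(\Lambda_nm_n^{-p/2},(\log n)^p),\qquad(\tau_t,N_t)=(n^{-1/2},n).
\]
Then $\tau_t\le\tau_\alpha\le\tau_\beta(\log n)^{-c}$ and $\tau_\alpha^2N_\alpha\le\Lambda_n^{p+2}$. For a list $\mathsf I$, let $\tau_{\mathsf I}$ be the product of the sizes of its entries. Let $\star$ be the first of $\beta,\alpha,t$ that occurs in $\mathsf I$. We claim that
\begin{equation}\label{eq:BI}
 \norm{B_{\mathsf I}}_\op\le C\tau_{\mathsf I},\qquad\norm{B_{\mathsf I}}_*\le C\tau_{\mathsf I}N_\star .
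\end{equation}
If $t$ occurs, then $B_{\mathsf I}$ is $n^{-1/2}C_n^{-1}$ or zero, and the claim is clear. Otherwise $B_{\mathsf I}=B_n[\varphi]$ with $\varphi=\partial_{\mathsf I}f_\theta/f_\theta$. By \eqref{eq:family} and \eqref{eq:h},
\[
 |\varphi(\omega)|\le C\tau_{\mathsf I}(1+|\omega|^\gamma/\log n)^3 .
\]
If $\beta$ occurs, every term of $\varphi$ contains a derivative of $R_2$, so $|\varphi|\le C\tau_{\mathsf I}e^{-c|\omega|^\gamma}$. Then \eqref{eq:BI} follows from \eqref{eq:B} and Lemma~\ref{lem:rho}. If only $\alpha$ occurs, split $\varphi$ at $|\omega|^\gamma=A\log n$ with $A$ large. The inner part is bounded by $C\tau_{\mathsf I}$, and we use \eqref{eq:B} with $\int\rho_n\le CN_\alpha$. The outer part contributes nuclear norm at most $\tau_{\mathsf I}$, because $\rho_n\le nf_\theta/t$.

For a product $B$ of total order $j$, let $\star$ be the first of $\beta,\alpha,t$ that occurs in it. Use the nuclear norm for one factor containing $\star$, and the operator norm for the others. This gives $\norm B_\op\le C\tau_\star^j$ and $\norm B_*\le C\tau_\star^jN_\star$. Since $\norm B_\Fr^2\le\norm B_\op\norm B_*$, part (ii) follows.

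For (iii), the three kinds of cross term are bounded by constant multiples of $\tau_\alpha\tau_\beta N_\beta$, $\tau_t\tau_\beta N_\beta$ and $\tau_t\tau_\alpha N_\alpha$. All three tend to zero.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sep}}

\begin{proof}
Write $\Bh$ for the distance in the statement. It suffices to prove the bound with $h$ replaced by each of $h_t$, $h_\beta$ and $h_\alpha$. All $f_\theta$ with $\theta\in\Theta'$ lie in one class $\cF(\gamma,\lambda_-,M)$. We apply Lemmas~\ref{lem:recovery} and~\ref{lem:extrap} to this class.

\textbf{Step 1: the nugget.} On the subspace of Lemma~\ref{lem:deriv}(i), the ratio $v^\top C_n(\theta)v/|v|^2$ lies in $[t,t+n^{-2}]$. Apply \eqref{eq:subspace} with $n/2\le d\le n$, $\delta=|\log(t/t^*)|$ and $\eta=O(n^{-2})$. This gives $\Bh\ge ch_t^2-o(1)$.

\textbf{Step 2: the bulk.} Write $\vartheta=(\alpha,\beta)$. The components of $\nabla_\vartheta\log f_{\theta^*}$ are linearly independent. Indeed, letting $|\omega|\to\infty$ in a linear relation removes the $\alpha$-coordinates, and Assumption~\ref{ass:family}(b) removes the rest. Hence the vectors $\nabla_\vartheta K_{\theta^*}(z)$, $z\in\mathbb Q^p$, span the $\vartheta$-space.

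Near $\vartheta^*$ we use finitely many of these vectors that span. Away from $\vartheta^*$ we use injectivity and compactness. We obtain a finite set $\mathcal Z\subset\mathbb Q^p$ with
\begin{equation}\label{eq:lags}
 \sum_{z\in\mathcal Z}\{K_\theta(z)-K_{\theta^*}(z)\}^2\ge c|\vartheta-\vartheta^*|^2,\qquad\theta\in\Theta'.
\end{equation}
Choose a cubic lattice containing $\mathcal Z$. Let $y$ run over its points in the ball of radius $H_n(\gamma,\lambda_-)/2$. Their number is of order $V_n$. Consider the randomized statistic $(\widehat F(y)+\xi_y)_y$, where the $\xi_y$ are independent standard normal variables.

By Lemma~\ref{lem:extrap}, its covariance differs by $o(1)$ in Frobenius norm from $\Sigma_\theta=I+[K_\theta(y-y')]$. The periodization of $f_\theta$ is uniformly bounded, so $I\preceq\Sigma_\theta\preceq CI$. The eigenvalues in (F2) therefore stay in a compact subset of $(0,\infty)$. Each lag in $\mathcal Z$ occurs at least $cV_n$ times among the differences $y-y'$. By (F2) and \eqref{eq:lags},
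\[
 \Bh\ge c\norm{\Sigma_\theta-\Sigma_{\theta^*}}_\Fr^2-o(1)\ge c|h_\beta|^2-o(1).
\]

\textbf{Step 3: polynomials are observable.} Let $\norm\cdot_\theta$ be the norm of $L^2(f_\theta)$. On the ball of radius $m^{1/\gamma}$ we have $f_\theta\ge e^{-Cm}$. By (F3), a polynomial $P$ of degree at most $m$ is bounded on this ball by $e^{C_2m}\norm P_\theta$. Here $C_2$ depends only on the family and on $\Theta'$. Apply Lemma~\ref{lem:recovery} with $A=C_2+1$. This fixes $m\asymp m_n$ such that, for all $\theta,\theta'\in\Theta'$,
\begin{equation}\label{eq:observable}
 \bigl|\{v(P)^*C_n(\theta')v(P)\}^{1/2}-\norm P_{\theta'}\bigr|\le e^{-m}\norm P_\theta .
\end{equation}
In particular, $P\mapsto v(P)$ is injective.

\textbf{Step 4: polynomials concentrated on a shell.} Let $r_0=c_1m^{1/\gamma}$, with $c_1$ so small that $\alpha_2\gamma(2r_0)^\gamma\le m$ on $\Theta'$. Fix $\delta_0\in(0,\frac12)$, and put $\mathcal S_r=\{\omega:|\log(|\omega|/r)|\le\delta_0\}$. For $r\in[r_0,2r_0]$ and $\theta\in\Theta'$, let $j=\lfloor\alpha_2\gamma r^\gamma/4\rfloor$ and
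\[
 \mathcal P_{\theta,r}=\{|\omega|^{2j}q(i\omega):\ q\text{ a real polynomial of degree at most }\eta m\}.
\]
For $\eta\le\frac12$ these polynomials have degree at most $m$. They form a real space of dimension $\asymp m^p$. We claim that, for a small constant $\eta$,
\begin{equation}\label{eq:shell}
 \int_{\R^p\setminus\mathcal S_r}|P|^2f_\theta\le e^{-cm}\norm P_\theta^2,\qquad P\in\mathcal P_{\theta,r}.
\end{equation}
Write $|\omega|=re^\tau$. By \eqref{eq:family}, there is a number $E$ not depending on $\omega$ such that
\[
 \log\{|\omega|^{4j}f_\theta(\omega)\}=E-\alpha_2r^\gamma(e^{\gamma\tau}-1-\gamma\tau)+O(\log m+|\tau|).
\]
For $|\tau|>\delta_0$ this is at most $E-c_3m(1+|\tau|)$, for some $c_3>0$. Let $D$ be a ball of radius $\delta_1r$ centered on the sphere $|\omega|=r$. If the constant $\delta_1$ is small, the same expression is at least $E-c_3m/4$ on $D$. By (F3), if $\eta$ is small in terms of $\delta_1$ and $c_3$, then for all $\omega$
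\[
 |q(i\omega)|^2\le e^{c_3m(1+|\tau|)/2}\avg_D|q(i\,\cdot)|^2 .
\]
So the left side of \eqref{eq:shell} is at most $Cr^pe^{E-c_3m/2}\avg_D|q(i\,\cdot)|^2$. On the other hand, $\int_D|P|^2f_\theta\ge cr^pe^{E-c_3m/4}\avg_D|q(i\,\cdot)|^2$. This proves \eqref{eq:shell}.

\textbf{Step 5: the tail.} Put
\[
 \mathbf d=(d_0,d_1,d_2)=(\delta\alpha_0+\delta\alpha_1\log r_0,\ \delta\alpha_1,\ r_0^\gamma\delta\alpha_2).
\]
Then $|\mathbf d|\asymp m^{-p/2}|h_\alpha|$ and $|\delta\alpha|\le C|\mathbf d|\log m$. Assumption~\ref{ass:family}(a) gives $|R_1(\alpha,\omega)-R_1(\alpha^*,\omega)|\le C|\delta\alpha|\jo^{-c}$. Hence, uniformly for $u=|\omega|/r_0\in[\frac12,4]$,
\[
 \log\frac{f_\theta(\omega)}{f_{\theta^*}(\omega)}=d_0+d_1\log u-d_2u^\gamma+o(|\mathbf d|)+O(e^{-cm}).
\]
The functions $1$, $\log u$ and $u^\gamma$ are linearly independent on $[1,2]$. So the main term has modulus at least $c|\mathbf d|$ at some $u_0\in[1,2]$. Its derivative is $O(|\mathbf d|)$. Thus, for a small constant $\delta_0$ and $r=u_0r_0$, we can label $\{\theta,\theta^*\}$ as $\{\theta_+,\theta_-\}$ so that
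\[
 \log(f_{\theta_+}/f_{\theta_-})\ge c|\mathbf d|-Ce^{-cm}\quad\text{on }\mathcal S_r .
\]
Let $P\in\mathcal P_{\theta_-,r}$. Restricting the integral to $\mathcal S_r$ and using \eqref{eq:shell}, we get
\[
 \norm P_{\theta_+}^2\ge\exp(c|\mathbf d|-Ce^{-cm})\norm P_{\theta_-}^2 .
\]
Apply \eqref{eq:observable} with $\theta=\theta'=\theta_+$ and with $\theta=\theta'=\theta_-$. The same inequality, with other constants in the error term, then holds between the quadratic forms of $C_n(\theta_+)$ and $C_n(\theta_-)$ on the real subspace $v(\mathcal P_{\theta_-,r})$. This subspace has dimension $\asymp m^p$, and $m^pe^{-cm}\to0$. By \eqref{eq:subspace},
\[
 \Bh\ge cm^p\min(|\mathbf d|^2,|\mathbf d|)-o(1)\ge c\min(|h_\alpha|^2,|h_\alpha|)-o(1).\qedhere
\]
\end{proof}

\end{document}
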